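\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{mathrsfs,amsthm,amssymb,amsmath}
\allowdisplaybreaks

\newtheorem{conjecture}{Conjecture}
\newtheorem{question}[conjecture]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\NN{\mathbb N}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}\def\EE{\mathbb E}
\def\M{\mathscr M}\def\X{\mathcal X}\def\D{\mathcal D}\def\C{\mathcal C}
\def\p{\mathfrak p}\def\bc{\mathbf c}\def\bg{\mathbf g}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\fl}{fl}\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Err}{Err}\DeclareMathOperator{\dev}{dev}

\title{The second-order term for the largest $(k,\ell)$-sum-free subsets}
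\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M_{(k,\ell)}(N)$ be the size of the largest $(k,\ell)$-sum-free subset that can be guaranteed in a set of $N$ positive integers. We prove that
\[
\M_{(k,\ell)}(N)=\frac{N}{k+\ell}+N^{1/2+o(1)}
\]
for almost all pairs $k>\ell$, including every coprime pair with $k\geq\ell+2$. The upper bound holds for all $k>\ell$, even if only solutions in distinct integers are forbidden. In particular, there are sets of $N$ positive integers with no sum-free subset larger than $N/3+N^{1/2+o(1)}$, and a conjecture of Jing and Wu on restricted $(k,\ell)$-sum-free sets holds.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Erd\H os \cite{Er} from 1965 says that among any $N$ positive integers one can find $N/3$ with no solution to $x+y=z$. How much better can one do? More generally, let $k>\ell\geq1$, and call a set \emph{$(k,\ell)$-sum-free} if it has no solution to
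\begin{equation}\label{eq:eq}
x_1+\dots+x_k=x_{k+1}+\dots+x_{k+\ell}.
\end{equation}
Write $\M_{(k,\ell)}(N)$ for the minimum, over all sets $A$ of $N$ positive integers, of the size of the largest such subset of $A$. Erd\H os's argument selects those $n\in A$ for which $n\theta$ falls in a suitable arc of $\RR/\ZZ$, and gives $\M_{(k,\ell)}(N)\geq N/(k+\ell)$. The constant $1/(k+\ell)$ is optimal. This is due to Eberhard, Green, and Manners \cite{EGM} for $(2,1)$, to Eberhard \cite{Eb} for $(k,1)$, and to Jing and Wu \cite{JW} in general.

It remains to find the size of the excess $\M_{(k,\ell)}(N)-N/(k+\ell)$. For $(2,1)$, Alon and Kleitman \cite{AK} and Bourgain \cite{Bou} bounded it below by positive constants. Bedert \cite{Bed} proved that it is $\gg\log\log N$, and Han and Zhong \cite{HZ} that it is $\gg\sqrt{\log N}$. In the other direction, Zhang \cite{Zh} showed that it is $O(N/\log N)$. A lower bound of order $\log N/\log\log N$ was obtained by Bourgain \cite{Bou} for $(3,1)$, and by Jing and Wu \cite{JW,JW2} for several infinite families.

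We determine the exponent of the excess for almost all pairs. Call $(k,\ell)$ \emph{regular} if $k\geq\ell+2$ and either $\gcd(k,\ell)=1$ or $(k^2-\ell^2)/\gcd(k,\ell)^2$ is not a prime power. The pairs $(k,1)$ with $k\geq3$ are regular, and so is every pair for which $k-\ell$ does not divide $2\ell$.

\begin{theorem}\label{thm:main}
Let $k>\ell\geq1$. As $N\to\infty$, the following hold.\smallskip

\noindent\emph{(i)} If $(k,\ell)$ is regular, then for some $c=c(k,\ell)>0$,
\[
\M_{(k,\ell)}(N)\geq\frac N{k+\ell}+\sqrt N\exp\big(-(\log N)^{1-c}\big).
\]
\emph{(ii)} For every pair, $\M_{(k,\ell)}(N)\leq\frac N{k+\ell}+N^{1/2+o(1)}$.\smallskip

\noindent Hence $\M_{(k,\ell)}(N)=\frac N{k+\ell}+N^{1/2+o(1)}$ for every regular pair.
\end{theorem}

In Bourgain's case this reads $\M_{(3,1)}(N)=N/4+N^{1/2+o(1)}$. For the remaining pairs, among them the classical pair $(2,1)$, we prove only the upper bound.

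Let $\widehat\M_{(k,\ell)}(N)$ be the restricted version of $\M_{(k,\ell)}(N)$, in which \eqref{eq:eq} is forbidden only when the summands on each side are distinct. Jing and Wu proved that $\widehat\M_{(k,\ell)}(N)\sim N/(k+\ell)$ for $k\leq2\ell+1$, and conjectured the same for larger $k$ \cite[Conjecture 4]{JW}. Their conjecture and Theorem~\ref{thm:main}(ii) both follow from our second result.

\begin{theorem}\label{thm:upper}
Let $k>\ell\geq1$. There is a set of $N$ positive integers in which every subset of size greater than $\frac N{k+\ell}+N^{1/2+o(1)}$ contains a solution to \eqref{eq:eq} in $k+\ell$ distinct integers.
\end{theorem}

\subsection*{Overview}
Section 2 collects standard tools. The lower bound is proved in Section 3. As in \cite{Bou,JW}, we play a $(k,\ell)$-sum-free arc against its reflection. The new point is that, after averaging over dilations, the two counting functions are negatively correlated. This lets us work in $L^2$, where earlier arguments needed Littlewood-type estimates in $L^1$.

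The set in Theorem~\ref{thm:upper} is a random subset of a union of about $\sqrt N$ generalized progressions, each of size about $\sqrt N$. The use of weights on nested subprogressions, followed by random rounding, comes from \cite{EGM}. In Section 5 we show that on one progression a nearly extremal subset follows a rotation, and that departing from the rotation has a linear cost. Zhang \cite{Zh} also combines stability at a fixed accuracy with a count near the ends of the arc. A rotation can gain substantially only if its frequency is close to a rational. Section 4 constructs random dilations that turn such a gain into a larger loss. Section 6 combines these results in two local inequalities.

In Section 7 we overlap the progressions so that their frequencies must come from a single $\theta\in\RR/\ZZ$, after which the random errors cancel. This step is in the spirit of linearity testing \cite{BLR}, and it uses the product parity-check code of Elias \cite{El}. Section 8 contains open problems.

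\section{Preliminaries}

\subsection{Notation}
Put $m=k+\ell$. Let $\sigma_i=1$ for $i\leq k$ and $\sigma_i=-1$ for $k<i\leq m$. A \emph{solution} in an abelian group is an $m$-tuple with $\sum\sigma_ix_i=0$. We write $\TT=\RR/\ZZ$, $e(x)=e^{2\pi ix}$ and $[Y]=\ZZ\cap[1,Y]$. For $\theta\in\TT^d$, let $\|\theta\|$ be the largest distance from a coordinate to $0$. For functions on $\ZZ^d$, put $f(V)=\sum_{x\in V}f(x)$ and $\langle w,f\rangle=\sum_xw(x)f(x)$.

A \emph{centre} is a point $a\in\TT$ with $(k-\ell)a=1/2$. Let $I(a,s)$ be the closed arc with midpoint $a$ and length $1/m+2s$, with $I(a,1)=\TT$. The interior of $I(a,0)$ is $(k,\ell)$-sum-free. Put $s_0=1/(1000m^2)$. Since $\|a\|\geq1/(2k-2\ell)$, the arc $I(a,2s_0)$ is at distance at least $1/(2m^2)$ from $0$. A \emph{rotation} is a pair $\p=(\theta,a)$, where $\theta\in\TT^d$ and $a$ is a centre. We put
\[
U(\p,s)=\{x\in\ZZ^d:\theta\cdot x\in I(a,s)\}.
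\]
Changing the sign of both $\theta$ and $a$ does not change this set.

From Section 4 on, $r$ is a fixed integer, large in terms of $m$, and $L$ is an integer tending to infinity. Implied constants may then depend on $k,\ell,r$.

\subsection{Discrepancy}
For $\theta\in\TT^d$ let
\[
\disc(\theta,Y)=Y^{-d}\sup_{P,I}\big|\#\{x\in P:\theta\cdot x\in I\}-|I||P|\big|,
\]
where $I$ is an arc and $P$ is a product of intervals, each of at most $Y$ integers. The Erd\H os--Tur\'an inequality gives, for $H\geq1$,
\begin{equation}\label{eq:ET}
\disc(\theta,Y)\ll\frac1H+\sum_{h\leq H}\frac1h\prod_{i=1}^d\frac1{1+Y\|h\theta_i\|}.
\end{equation}
Given an integer $Q\geq8$, let $q(\theta,Y)$ be the least $q\in[Q]$ with $Y\|q\theta\|\leq Q^2$, or $\infty$ if there is none.

If $Y\geq Q^5$, then every $h\in[Q]$ with $Y\|h\theta\|\leq Q^2$ is a multiple of $q=q(\theta,Y)$. Indeed, $g=\gcd(h,q)$ has $\|g\theta\|\leq2Q^3/Y$. Thus $\|q\theta\|=(q/g)\|g\theta\|$, and $g=q$ by minimality. Taking $H=Q$ in \eqref{eq:ET}, we get
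\begin{equation}\label{eq:ETq}
\disc(\theta,Y')\ll\frac{\log Q}{q(\theta,Y)}+\frac1Q\qquad(Y'\geq Y\geq Q^5).
\end{equation}

\subsection{Kneser's inequality and Cauchy's equation}
Let $A_1,A_2$ have positive measure in a compact connected abelian group with Haar probability measure $\mu$. Then $\{1_{A_1}*1_{A_2}>0\}$ has measure at least $\min(1,\mu(A_1)+\mu(A_2))$. If its measure equals $\mu(A_1)+\mu(A_2)<1$, then up to null sets $A_1$ and $A_2$ are preimages of arcs under one nontrivial character. See \cite[Corollary 1.2 and Theorem 1.5]{Tao}, and \cite[Section 3]{Tao} for the passage to exact equality.

\begin{lemma}\label{lem:kneser}
Let $F_1,\dots,F_m$ be measurable $[0,1]$-valued functions with positive integrals on a compact connected abelian group. Suppose that $\prod F_i(x_i)=0$ for almost every solution. Then $\sum\int F_i\leq1$. If every integral is $1/m$, then there is a nontrivial $\TT$-valued character $\chi$ such that each $F_i$ is almost everywhere the indicator of $\chi^{-1}(I_i)$. Here the $I_i$ are arcs of length $1/m$ whose midpoints satisfy $\sum\sigma_ia_i=1/2$.
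\end{lemma}

\begin{proof}
Let $A_i=\sigma_i\{F_i>0\}$. The set where $1_{A_1}*\dots*1_{A_{m-1}}>0$ meets $-A_m$ in a null set, so the inequality above gives $\sum\mu(A_i)\leq1$. In the second case every $F_i$ is an indicator, and equality holds for each pair $A_1,A_i$. The character is determined up to sign by the largest nontrivial Fourier coefficient of $1_{A_1}$. Finally, $m$ open arcs of length $1/m$ contain no solution only when $\sum\sigma_ia_i=1/2$.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $Z$ be the trivial group or the profinite group $\widehat\ZZ^d$. Let $u_1,\dots,u_m$ be measurable functions on $(-1,1)^d\times Z$, all $\TT$-valued or all bounded and real-valued. If $\sum u_i(b_i)$ is constant on almost all solutions, then there is a continuous homomorphism $\lambda$ on $\RR^d\times Z$ such that each $u_i-\sigma_i\lambda$ is constant almost everywhere.
\end{lemma}

\begin{proof}
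Exponentiate in the first case, and average the equation over $m-1\geq2$ of the variables against continuous cutoffs. This shows that each $u_i$ agrees almost everywhere with a continuous function, so we may assume that the equation holds everywhere. Let $h$ have small real part. Moving $b_1$ by $h$ and compensating with $b_2$ expresses $u_1(b_1+h)-u_1(b_1)$ in terms of $b_2$ and $h$. Since $b_3$ can absorb a change of $b_1$, this difference is independent of $b_1$. Hence $u_1$ is affine. So is each $u_i$, and the equation matches their linear parts.
\end{proof}

\section{Lower bounds}

In this section we prove Theorem~\ref{thm:main}(i). Let $(k,\ell)$ be regular, and let $A$ be a set of $N$ positive integers. Put
\[
q_0=k^2-\ell^2,\qquad\alpha=\ell/q_0,\qquad\beta=k/q_0,\qquad\varphi=1_{(\alpha,\beta)}-1/m.
\]
The arc $(\alpha,\beta)$ is $(k,\ell)$-sum-free. It therefore suffices to bound $K=\sup_x\sum_{n\in A}\varphi(nx)$ from below. We regard $\widehat\varphi(n)=(e(-n\alpha)-e(-n\beta))/2\pi in$ as a function of $n\geq1$. Summing the logarithmic series gives
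\[
\zeta:=\sum_{n\geq1}\widehat\varphi(n)=-\frac1{2m}-\frac i2\int_\alpha^\beta\cot(\pi x)\,dx.
\]
The interval $(\alpha,\beta)\subset(0,1/2)$ has length $1/m$ and midpoint at most $1/4$. By strict convexity the integral exceeds $1/m$. Hence
\begin{equation}\label{eq:zeta}
\operatorname{Re}(\zeta^2)<0.
\end{equation}

Here $*$ will denote Dirichlet convolution. We look for an average $g$ of dilates of $1_A$ such that $g*\widehat\varphi$ is close to $\zeta g$. Let $\psi$ be a random completely multiplicative function, with the $\psi(p)$ independent and uniform on the unit circle. The map $g\mapsto\widetilde g=\sum g(n)\psi(n)$ is an isometry from $\ell^2$ into $L^2$, and it turns convolutions into products. Put $P=\log N$. The following argument is that of Lewko and Radziwi\l\l{} \cite{LR} for GCD sums.

\begin{lemma}\label{lem:rough}
Let $g\in\ell^2$. Suppose that the integers in $\supp g$ take at most $N$ values once their prime factors $p\leq P$ are removed. For a Dirichlet character $\chi$, put $Z_\chi=\prod_{p>P}(1-\chi(p)\psi(p)/p)^{-1}$. Then $\|(Z_\chi-1)\widetilde g\|_2\ll\|g\|_2/\sqrt{\log P}$.
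\end{lemma}

\begin{proof}
Condition on $\psi(p)$ for $p\leq P$. Then $\widetilde g$ is a combination of at most $N$ characters, so $\|\widetilde g\|_\infty\leq\sqrt N\|\widetilde g\|_2$. With $j=\lceil\log N\rceil$, H\"older's inequality gives
\[
\|(Z_\chi-1)\widetilde g\|_2\leq N^{1/2j}\|\widetilde g\|_2\|Z_\chi-1\|_{2j}.
\]
We have $\log Z_\chi=\sum_{p>P}\chi(p)\psi(p)/p+O(1/P)$, and this sum is subgaussian with variance parameter $O(1/(P\log P))$. Using $|e^z-1|\leq|z|e^{|z|}$, we get $\|Z_\chi-1\|_{2j}\ll(\log P)^{-1/2}$.
\end{proof}

Fix a small $\delta>0$, and put $y=P^{1-\delta}$ and $t=\lceil P^2\rceil$. Define a probability measure $\lambda$ on the positive integers by
\[
\widetilde\lambda=\prod_{p\leq y}\Big(\frac{1+\psi(p)}2\Big)^t,
\]
and let $g=\lambda*1_A$. As all coefficients are nonnegative,
\begin{equation}\label{eq:gnorm}
\|g\|_2^2\geq N\|\lambda\|_2^2\geq N(t+1)^{-\pi(y)}\geq Ne^{-O(y)}.
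\end{equation}

\begin{lemma}\label{lem:symbol}
We have $\|g*\widehat\varphi-\zeta g\|_2\leq(O(\delta)+o(1))\|g\|_2$.
\end{lemma}

\begin{proof}
The function $n\widehat\varphi(n)$ has period $q_0$ and mean zero. Write $n=uv$, where every prime factor of $u$ divides $q_0$ and $\gcd(v,q_0)=1$. Then
\[
\widehat\varphi(uv)=\sum_{\chi\bmod q_0}b_\chi(u)\frac{\chi(v)}v,\qquad b_\chi(u)\ll\frac1u.
\]
The term of the principal character $\chi_0$ is obtained from $\widehat\varphi(n)$ by replacing $(\alpha,\beta)$ with $(j\alpha,j\beta)$ and averaging over reduced residues $j$ modulo $q_0$. This preserves the mean zero property, so $\sum_ub_{\chi_0}(u)=0$. The sum of the principal term over all $n$ is
\[
\frac1{2\pi i}\big(\EE_j\log|1-e(j\beta)|-\EE_j\log|1-e(j\alpha)|\big).
\]
If $\gcd(k,\ell)=1$, then $\alpha$ and $\beta$ have the same denominator, and this is zero. Otherwise both denominators are multiples of $q_0/\gcd(k,\ell)^2$, so neither is a prime power. The corresponding cyclotomic polynomials then equal $1$ at $1$, and both averages vanish. In either case, Abel summation gives
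\[
\zeta=\sum_\chi\zeta_\chi,\qquad\text{where }\zeta_{\chi_0}=0\text{ and }\zeta_\chi=L(1,\chi)\sum_ub_\chi(u)\text{ for }\chi\neq\chi_0.
\]

The transform of $\widehat\varphi$ is $\sum_\chi S_\chi Z_\chi$, where
\[
S_\chi=\widetilde b_\chi\prod_{p\leq P}(1-\chi(p)\psi(p)/p)^{-1}\ll\log P.
\]
Suppose that $|\psi(p)-1|\leq(\log P)^{-3}$ for all $p\leq y$. Then $\widetilde b_\chi=\sum_ub_\chi(u)+O((\log P)^{-3})$, and so $S_{\chi_0}=o(1)$. For $\chi\neq\chi_0$, Mertens' theorems show that the primes $p\leq y$ contribute $L(1,\chi)+o(1)$ to the product, and the others contribute $1+O(\delta)$. Thus $S_\chi=\zeta_\chi+O(\delta)+o(1)$ for every $\chi$.

For all other $\psi$ we have $|\widetilde g|\leq N\exp(-cP^2/\log^6P)$, which is negligible by \eqref{eq:gnorm}. Hence $\|(S_\chi-\zeta_\chi)\widetilde g\|_2\leq(O(\delta)+o(1))\|g\|_2$. Lemma~\ref{lem:rough}, applied to the function with transform $S_\chi\widetilde g$, removes the factor $Z_\chi$.
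\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The function $F(x)=\sum_ng(n)\varphi(nx)$ has mean zero and is at most $K$ everywhere. Its Fourier coefficient at $n\geq1$ is $(g*\widehat\varphi)(n)$. Therefore
\[
0\leq\int_\TT(K-F(x))(K-F(-x))\,dx=K^2+2\operatorname{Re}\sum_{n\geq1}(g*\widehat\varphi)(n)^2.
\]
For small $\delta$, Lemma~\ref{lem:symbol} and \eqref{eq:zeta} give $K^2\gg\|g\|_2^2$. Now use \eqref{eq:gnorm}, and take $c=\delta/2$.
\end{proof}

\section{Random dilations}

A frequency with denominator $q$ can gain a proportion of about $1/q$ on a progression. On a progression whose step is a multiple of $q$, it loses everything. We construct a distribution of steps and lengths for which the loss dominates.

Let $Q\geq8$ and $B\geq2$ be integers, let $Y_0>0$, and let $u$ be a random variable with values in $[Q]$. Take independent copies $u_i$ of $u$, and independent uniform $z_i\in[Q]$. Put
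\[
v_t=\prod_{i\leq t}u_iz_i,\qquad Y_t=Y_0Q^{-6t},\qquad T=\lceil B\log Q\rceil.
\]
Choose $t\in\{0,\dots,T\}$ with probability $\pi_t$ proportional to $e^{-t/B}$, and set $(v,Y)=(v_t,Y_t)$. Note that $vY\leq Y_0$ and $\pi_0\geq1/(2B)$. We call $(v,Y)$ \emph{null} for $\theta\in\TT^d$ if $Y\|v\theta\|\leq Q^{-2}$. Let $\rho(\theta)$ be the probability of this event.

\begin{lemma}\label{lem:tail}
With $u$ independent of $(v,Y)$, we have
\[
\EE\frac{1_{(v,Y)\text{ not null}}}{q(uv\theta,Y)}\leq\frac{4\rho(\theta)}B+\frac2Q,
\qquad
\rho(\theta)\geq\frac1{20}\min\Big(1,\EE\frac B{q(u\theta,Y_0)}\Big).
\]
\end{lemma}

\begin{proof}
Let $\rho_t$ be the probability that $(v_t,Y_t)$ is null. A null pair stays null at the next step. Also, the next pair is null if $q=q(u_{t+1}v_t\theta,Y_t)$ is finite and divides $z_{t+1}$, which has probability at least $1/(2q)$. So the first expectation is at most
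\[
2\sum_{t=0}^T\pi_t(\rho_{t+1}-\rho_t)\leq2\sum_{t=1}^T(\pi_{t-1}-\pi_t)\rho_t+2\pi_T\leq\frac{4\rho(\theta)}B+\frac2Q.
\]
Similarly, $(v_t,Y_t)$ is null if $q(u_i\theta,Y_0)$ divides $z_i$ for some $i\leq t$. These events are independent, and $t\geq B$ with probability at least $1/5$. This gives the second bound.
\end{proof}

We use this construction twice. Until Section 7, the parameters are
\[
Q=\lceil\exp((\log L)^{1/10})\rceil,\qquad B=\lceil\log^2Q\rceil,\qquad u=1,\qquad L/\log L\leq Y_0\leq L.
\]
Then $v\leq L^{o(1)}$ and $Y\geq L^{1-o(1)}$. Let $\tau$ be the distribution of $vx$, where $x$ is uniform in $[Y]^d$. Its nonzero values are $L^{-d+o(1)}$. Put $\varepsilon=Q^{-1/2}$, $L_*=L^{1-1/r}$, and
\[
\Delta(\theta)=\disc(\theta,L)+\EE\disc(v\theta,Y),\qquad
\D(\theta)=\log L\cdot\EE\sum_{h\leq L^r}\frac1h\prod_{i=1}^d\frac1{1+L_*\|hv\theta_i\|}.
\]
Deleting coordinates of $\theta$ can only increase $\D(\theta)$.

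\begin{corollary}\label{cor:tail}
Let $I$ be an arc of length at least $1/(2m)$, at distance at least $1/(2m^2)$ from $0$. Let $C$ be a fixed positive integer.\smallskip

\noindent\emph{(i)} If $\rho(\theta)\geq1/20$, then $\tau(\theta\cdot x\in I)\leq|I|-1/(50m)$.\smallskip

\noindent\emph{(ii)} Otherwise, $\tau(\theta\cdot x\in I)+C\disc(\theta,L)\leq|I|+O_C(\min(\varepsilon,\Delta(\theta)))$.\smallskip

\noindent\emph{(iii)} If $L\|\theta-\theta^*\|\leq\delta\leq1$, then $\Delta(C\theta)\ll_C\varepsilon\delta+\D(\theta^*)+L^{-r}$.
\end{corollary}

\begin{proof}
A null pair contributes nothing to $\tau(\theta\cdot x\in I)$. So \eqref{eq:ETq} and Lemma~\ref{lem:tail} give, with $\rho=\rho(\theta)$,
\[
\tau(\theta\cdot x\in I)\leq(1-\rho)|I|+O\Big(\frac\rho{\log Q}+\frac{\log Q}Q\Big).
\]
This proves (i). If $\rho<1/20$, the same two results give $\disc(\theta,L)\ll\rho/\log Q+1/Q$. The left side of (ii) is then at most $|I|+\varepsilon$, and it is always at most $|I|+O_C(\Delta(\theta))$.

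For (iii), use \eqref{eq:ET} with $H=\min(L^r/C,1/(\varepsilon\delta))$. For $h\leq H$ we have $L_*\|Chv(\theta-\theta^*)\|\leq1$, so $\theta$ may be replaced by $\theta^*$ in each factor at scale $L_*$. The term $\disc(C\theta,L)$ is covered because $v=1$ with probability at least $1/\log L$.
\end{proof}

\section{Structure of $(k,\ell)$-sum-free sets in a box}

\subsection{Pseudorandom models}
Let $d\in\{r-1,r,r+2\}$, and put
\[
\Lambda=L^{13},\qquad E=\Lambda^{12}L^{-r},\qquad\X=\ZZ^d\cap[-4kL,4kL]^d.
\]
A \emph{slab} is a set $\{x\in P:\theta\cdot x\in I\}$, where $P\subseteq\X$ is a product of arithmetic progressions and $I$ is an arc. There are $L^{O(1)}$ slabs, since membership is decided by $L^{O(1)}$ hyperplanes in the space of $\theta$ and the endpoints of $I$.

A \emph{model} consists of a homomorphism $\pi:\ZZ^d\to\ZZ$ with at most $L^3$ zeros in $\X-\X$, and a function $\nu:\X\to[0,\Lambda]$ with the following properties.
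\begin{itemize}
\item[(R1)] We have $|\langle u,\nu-1\rangle|\leq\Lambda\|u\|_2$ whenever $u=u_0(1_{V_1\cap V_2}-1_{V_3})$. Here the $V_i$ are slabs, and $u_0$ is a character of order at most $L^2$ or one of the boundedly many weights used in Section 6. The latter are not needed in this section.
\item[(R2)] For every slab $V$ and every finite $T\subset\ZZ^d$,
\[
\Big\|\sum_{t\in T}\big(1_V(\nu-1)\big)(\cdot+t)\Big\|_2^2\leq\Lambda\big(|T||V|+|T|^2|V|^{1/2}\big).
\]
\end{itemize}
A function $f$ supported on $\X$ is \emph{admissible} if $0\leq f\leq\nu$ and $\supp f$ has no solution with $\pi(x_1),\dots,\pi(x_m)$ distinct.

\begin{lemma}\label{lem:pigeon}
Let $V,V'$ be slabs with $\pm V+T\subseteq V'$, for a fixed sign, where $|T|,|V'|\geq\Lambda^7$. Let $0\leq f\leq\nu$. Suppose that for each $t\in T$ we have $f(y)f(\pm y+t)=0$ for all but $O(\Lambda)$ points $y$. Then $f(V)+f(V')\leq(1+o(1))|V'|$.
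\end{lemma}

\begin{proof}
If $f(y)f(y')=0$, then $f(y)\nu(y')\leq\nu(y)(\nu(y')-f(y'))$. Take $y'=\pm y+t$, sum over $y\in V$, and average over $t$. The exceptional points contribute $O(\Lambda^3)$. By Cauchy--Schwarz and (R2), we may replace $\nu(y')$ on the left and $\nu(y)$ on the right by $1$, with an error
\[
\ll\Lambda^{3/2}|V'|\big(|T|^{-1}+|V'|^{-1/2}\big)^{1/2}=o(|V'|).
\]
Hence $f(V)\leq\nu(V')-f(V')+o(|V'|)$, and (R1) finishes the proof.
\end{proof}

We always apply this lemma as follows. Let $f$ be admissible, and suppose that each of $m-2$ variables is assigned a set of at least $\Lambda^8$ points of $\supp f$. Fix $m-3$ of these variables and let the last one vary, keeping their images under $\pi$ distinct. The equation for the two remaining variables reads $y'=\pm y+t$. After discarding those $t$ with $\pi(t)=0$, we have a set $T$ as in the lemma.

\subsection{Passing to a limit}\label{sec:limit}
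We use a limit construction of the kind studied by Szegedy \cite{Sz}. Consider a sequence of models with $L\to\infty$, each with an admissible $f$. Limits are taken along a nonprincipal ultrafilter. Put $C=10km$. Suppose that
\[
f_i(x)=f(y_i+R'x)\quad\text{for }x\in\ZZ^d\cap[0,CL')^d,
\]
where $(y_i)$ is a solution, $R'$ is a positive integer, and $L'=L^{1-o(1)}$. Choose $M\sim2mCL'$ so that every fixed integer eventually divides $M$, and regard the $f_i$ as functions on $(\ZZ/M\ZZ)^d$.

By (R1), $f_i$ has a majorant $\nu_i$ such that the normalized Fourier coefficients of $\nu_i-1$ are $O(L^{-d/3})$. List the characters $\gamma_1,\gamma_2,\dots$ in decreasing order of $|\widehat f_i|$. Duality and Cauchy--Schwarz with weight $\nu_i$ give $j|\widehat f_i(\gamma_j)|\ll(j+j^2L^{-d/3})^{1/2}$. Since $\sum|\widehat f_i|^2\ll\Lambda$, it follows that
\begin{equation}\label{eq:tight}
\sum_{j>j_0}|\widehat f_i(\gamma_j)|^3\ll j_0^{-1/2}+o(1).
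\end{equation}

The ultraproduct of the dual groups contains $\Gamma_0=\ZZ^d\oplus(\QQ/\ZZ)^d$, generated by the characters $x_i/M$ and the characters of fixed order. The quotient by $\Gamma_0$ is torsion-free, by the choice of $M$. Let $\Gamma$ be the countable group generated by $\Gamma_0$ and the $\gamma_j$, for all $i$ and all fixed $j$. Its dual $G$ maps onto $\TT^d\times\widehat\ZZ^d$ with connected kernel $G_0$.

Bochner's theorem, applied to the limits of $\widehat f_i$ and of $\widehat\nu_i-\widehat f_i$, gives functions $F_i:G\to[0,1]$ with $\widehat F_i=\lim\widehat f_i$. Every solution counted by the $f_i$ has two entries with the same image under $\pi$. The normalized count is thus $O(\Lambda^{m+1}M^{-d})=o(1)$. By \eqref{eq:tight} and H\"older's inequality, the count for the $F_i$ is zero.

We write points of the base as $b=(t,z)\in[0,C]^d\times\widehat\ZZ^d$, where $t$ corresponds to $x/L'$. Let $\alpha_i(b)$ be the mean of $F_i$ on the fibre over $b$. By Fubini's theorem, Lemma~\ref{lem:kneser} applies to the fibres over almost every solution $(b_i)$ with all $\alpha_i(b_i)>0$.

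\subsection{Nested cells}
Put $\mathbf 1=(1,\dots,1)$ and
\[
D_c=c\mathbf 1+(-1,1)^d,\qquad D=\bigcup_{c=1}^{2k}D_c,\qquad D^+=\bigcup_{c=1}^{2k}\big(c\mathbf 1+[-\tfrac32,\tfrac32]^d\big).
\]
The open set $D$ is connected and lies in the positive orthant, and $D^+\supset[-\frac12,\frac12]^d$. Each $c\in[2k]$ occurs in a solution with entries in $[2k]$: as the first entry if $c\leq k$, and as the last otherwise. Hence
\begin{equation}\label{eq:complete}
\text{every $t\in D^+$ occurs in a solution whose other entries lie in $D$.}
\end{equation}

We define two random solutions. For the first, choose a solution $(c_i)$ in $[2k]$ uniformly, and then a solution with $t_i\in D_{c_i}$ uniformly. Let $W_1$ be the average of the densities of $t_1,\dots,t_m$. For the second, fix $(c_i)$ with $c_1=1$, set $t_1=0$, and choose the other $t_i\in D_{c_i}$ uniformly subject to the equation. Let $W_2$ be the average of the densities of $t_2,\dots,t_m$. Both $W_1$ and $W_2$ are finite sums of products of one-variable functions of bounded variation, and $W_1\gg1$ on $D$.

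Let $\eta>0$ be small, and let $R\geq10km$ and $J$ be integers. These will be constants, and $L$ is always large in terms of them. For $0\leq j<J$, put $L_j=L/R^j$. \emph{Cell $j$} is $R^j\ZZ^d\cap L_jD$, with the weight
\[
w_j(x)=(R^j/L_j)^dW(x/L_j),\qquad W=W_1+\eta(m-1)W_2.
\]
Its \emph{range} is $R^j\ZZ^d\cap L_jD^+$, which contains all later cells. We divide cell $j$ into \emph{$q$-parts}, using the grid of side $L_j/q$ and the residue classes modulo $qR^j$. The \emph{excess} of $f$ for a weight $w$ is $\ex(w)=\langle w,f-1/m\rangle$.

\begin{lemma}\label{lem:tri}
There are $0<\kappa<1/(3m)$ and $q_1$, independent of $R$ and $J$, with the following property when $\eta=\kappa/(10m^2)$. For every admissible $f$ and every $j$, one of these holds.
\begin{itemize}
\item[(a)] $\ex(w_j)\leq-\kappa/2$.
\item[(b)] The mean of $f$ on some $q_1$-part of cell $j$ is at least $1/m+\kappa$.
\item[(c)] For some rotation $\p$, all but $\Lambda^9$ points of $\supp f$ in the range of cell $j$ lie in $U(\p,s_0)$.
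\end{itemize}
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\kappa\to0$, with $q_1$ eventually divisible by every integer, and with $L$ growing sufficiently fast. Apply Section~\ref{sec:limit} with $y_i=0$, $R'=R^j$ and $L'=L_j/R^j$, and write $F,\alpha$ for the common limits. The failure of (b) gives $\alpha\leq1/m$ on $D\times\widehat\ZZ^d$. The failure of (a) gives $\int W_1\alpha\geq1/m$. So $\alpha=1/m$ almost everywhere on this set.

By Lemma~\ref{lem:kneser}, almost every fibre of $F$ is the indicator of the preimage of an arc under a nontrivial character of $G_0$. Up to sign, the character is the same on all the fibres of almost every solution. Two entries of a solution can be varied independently, and $D$ is connected. So one character serves almost everywhere, and we extend it to a character $\chi$ of $G$.

Let $a(b)$ be the midpoint of the arc over $b$. Then $\sum\sigma_ia(b_i)=1/2$ for almost every solution. Lemma~\ref{lem:cauchy}, applied on the overlapping cubes $D_c$, gives $a(t,z)=a-\lambda\cdot t-\gamma\cdot z$, where $\lambda\in\RR^d$, $\gamma\in(\QQ/\ZZ)^d$, and $a$ is a centre. Represent $\chi$ by a sequence in $\TT^d$, and choose $\theta$ with $R^j\theta=\chi+\lambda/L'+\gamma$. Under $x\mapsto(x/L_j,\theta\cdot x)$, cell $j$ becomes equidistributed in $D\times\TT$, and $f$ converges weakly to the indicator of $D\times I(a,0)$.

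Since (c) fails, compactness gives a point $(t,\phi)\in D^+\times(\TT\setminus I(a,0))$, each neighbourhood of which contains the images of $\Lambda^8$ points of $\supp f\cap R^j\ZZ^d$. It can be completed to a solution by points in the interior of $D\times I(a,0)$. For the first coordinate this is \eqref{eq:complete}. For the second, the $m-1$ open arcs exclude only the values $\phi\in I(a,0)$.

Apply Lemma~\ref{lem:pigeon} to slabs $V,V'$ given by small neighbourhoods of two of these interior points. On both slabs $f$ has mean $1+o(1)$, and $|V|\gg|V'|$. This is a contradiction.
\end{proof}

The next lemma shows that alternative (b) causes a loss in most later cells.

\begin{lemma}\label{lem:two}
Given $0<\kappa'<1/(3m)$ and $q$, there are $J_0$ and $R_0$ with the following property whenever $R_0\mid R$. If an admissible $f$ has mean at least $1/m+\kappa'$ on a $q$-part of cell $i$, then $\ex(w_j)\leq-\kappa'/m$ for all but $J_0$ of the indices $j>i$.
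\end{lemma}

\begin{proof}
Let $C=10km$, and assume that $Cq\mid R$. For $j>i$, partition the given $q$-part by the grid of side $L_j$ and the classes modulo $R^j$. Let $E_j$ be the conditional expectation of $f$ on this partition. By (R1), $0\leq E_j\leq2$. Given $\xi>0$, orthogonality shows that $E_{j+1}-E_{j-1}$ has mean square at most $\xi$ for all but $8/\xi+2$ indices $j$.

Take such a $j$. We have $E_{j-1}\geq1/m+3\kappa'/4$ on a proportion at least $\kappa'/8$ of the part. So there is a cube of side $CL_j$, within one class modulo $R^j$, on which $E_{j+1}\geq1/m+\kappa'/2$ outside a proportion $O_{\kappa'}(\xi)$.

We claim that $\ex(w_j)\leq-\kappa'/m$ if $\xi$ is small and $R$ is sufficiently divisible. Otherwise take counterexamples with $\xi\to0$ and with $R$ eventually divisible by every integer. Apply Section~\ref{sec:limit}, with $y_1=y_m$ the corner of the cube and the other $y_i$ zero. Then $\alpha_1=\alpha_m\geq1/m+\kappa'/2$ almost everywhere on $[0,C]^d\times\widehat\ZZ^d$. Any $b_2,\dots,b_{m-1}$ over $D$ have an open set of completions over this cube. Lemma~\ref{lem:kneser} therefore gives $\alpha_2\leq1/m-\kappa'/(m-2)$ almost everywhere over $D$. As $\int W\geq1$, this is a contradiction.
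\end{proof}

\subsection{The ends of the arc}
We now improve the accuracy in (c) from a constant to nearly $L^{-d}$. Fix $\eta$, $R$ and $J$. Call $x$ \emph{small} if $x\in R^J\ZZ^d$ and its coordinates are at most $R^JL/\log L$ in absolute value.

\begin{lemma}\label{lem:fine}
There is a constant $C_0$ with the following property. Let $\p=(\theta,a)$, and let $f$ be admissible and supported on the intersection of $U(\p,s)$ with the range of cell $j_0$. Suppose that
\begin{equation}\label{eq:srange}
C_0\big(\disc(R^J\theta,L)+\Lambda^{10}L^{-d}\big)\leq s\leq s_0.
\end{equation}
Then one of these holds.\smallskip

\noindent\emph{(i)} For some rotation $\p'$, all but $\Lambda^9$ points of $\supp f$ lie in $U(\p',s/2)$.\smallskip

\noindent\emph{(ii)} There is an arc $I_0$, with $I(a,-ms)\subseteq I_0\subseteq I(a,2s)$, that contains $\theta\cdot x$ for all but $\Lambda^9$ small points $x\in\supp f$, and
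\begin{equation}\label{eq:fine}
\sum_{j_0\leq j<J}\Big(\langle w_j,f-\nu1_{U(\p,0)}\rangle+\eta\big(|I_0|-\tfrac1m\big)\Big)\leq-\frac s{C_0}.
\end{equation}
\end{lemma}

\begin{proof}
Take counterexamples with $C_0,L\to\infty$. For a sign $\omega$, define the \emph{height}
\[
h^\omega(x)=s^{-1}\big(\omega(\theta\cdot x-a)-\tfrac1{2m}\big),
\]
where $\theta\cdot x-a$ is lifted to $[-\frac12,\frac12)$. Both heights are at most $1$ on $\supp f$. Since $a$ is a centre, a solution whose heights $h^{\omega\sigma_i}(x_i)$ lie in $[-2m,2m]$ satisfies $\sum_ih^{\omega\sigma_i}(x_i)=0$.

Map cell $j$ to $D\times\RR$ by $x\mapsto(x/L_j,h^\omega(x))$, and give each point mass $s^{-1}(R^j/L_j)^d$. By \eqref{eq:srange} and (R1), the image of $\nu$ tends to Lebesgue measure on $D\times(-2m,2m)$. So the image of $f$ tends to a density $F_j^\omega$ with values in $[0,1]$. Put
\[
u_j^\omega(t)=-m+\int_{-m}^1F_j^\omega(t,h)\,dh\in[-m,1].
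\]
Using $f\leq\nu$ at heights below $-m$, we get
\begin{equation}\label{eq:ulimit}
\lim s^{-1}\langle w_j,f-\nu1_{U(\p,0)}\rangle\leq\int W(u_j^++u_j^-).
\end{equation}

Fix $j$ and drop it from the notation. Call $(t,h)\in D^+\times[-m,1]$ \emph{$\omega$-popular} if each of its neighbourhoods contains the images of at least $\Lambda^8$ points of $\supp f\cap R^j\ZZ^d$, along the ultrafilter. A compact set with no popular point contains the images of only $O(\Lambda^8)$ such points. Points of $\supp F^\omega$ with $h\geq-m$ are popular, since $sL^d\geq\Lambda^{10}$. Hence, for almost every $t$, either $u^\omega(t)=-m$ or some $(t,h)$ with $h\geq u^\omega(t)$ is $\omega$-popular.

We claim that if $(t_i,h)$ is $\omega\sigma_i$-popular, then
\begin{equation}\label{eq:star}
h+\sum_{i'\neq i}u^{\omega\sigma_{i'}}(t_{i'})\leq0
\end{equation}
for almost every completion of $t_i$ to a solution by points of $D$. This is clear if one of the terms is $-m$. Otherwise set aside two indices other than $i$. Write $F,F'$ for their densities and $t,t'$ for their positions. At each remaining index $i'\neq i$, choose a popular height at least $u^{\omega\sigma_{i'}}(t_{i'})$. Let $H\leq m-2$ be the sum of these heights and $h$.

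Apply Lemma~\ref{lem:pigeon} to small neighbourhoods, and then use Lebesgue differentiation. We obtain $F(t,z)+F'(t',-H-z)\leq1$ for almost every $(t,z)$ at which both heights lie in $[-m,1]$. The two intervals $[-m,1]$ and $[-H-1,m-H]$ lie in $[-m,m-H]$. Therefore
\[
\int_{-m}^1F(t,z)\,dz+\int_{-m}^1F'(t',z)\,dz\leq2m-H,
\]
which proves \eqref{eq:star}. In particular,
\begin{equation}\label{eq:star2}
\sum_iu^{\omega\sigma_i}(t_i)\leq0\quad\text{for almost every solution in }D.
\end{equation}

Let $\beta^\omega$ be the largest height in $[-m,1]$, each neighbourhood of which contains $h^\omega(x)$ for $\Lambda^8$ small points $x\in\supp f$. Put $\beta^\omega=-m$ if there is none. Then either $\beta^\omega=-m$ or $(0,\beta^\omega)$ is $\omega$-popular in every cell. Average \eqref{eq:star2} over the first random solution, and \eqref{eq:star} over the second. Adding the two signs gives
\begin{equation}\label{eq:coupling}
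\int W_1(u_j^++u_j^-)\leq0,\qquad\beta^++\beta^-+(m-1)\int W_2(u_j^++u_j^-)\leq0.
\end{equation}

For fixed $0<\xi<1$, the arc with endpoints at heights $\beta^\pm+\xi$ is an allowed choice of $I_0$. Since (ii) fails, letting $\xi\to0$ and using \eqref{eq:ulimit} shows that all the inequalities \eqref{eq:coupling} are equalities. So equality holds in \eqref{eq:star2} almost surely for the first random solution.

Take $j=j_0$. By Lemma~\ref{lem:cauchy}, $u^\pm(t)=\pm\lambda\cdot t+c^\pm$ on $D$. Here $kc^++\ell c^-=kc^-+\ell c^+=0$, so $c^\pm=0$. It follows that $|\lambda\cdot t|\leq1$ on $D$, and hence $|\lambda\cdot t|\leq2$ on $D^+$. By \eqref{eq:complete} and \eqref{eq:star}, every $\omega$-popular point has $h\leq\omega\lambda\cdot t$.

Now replace $\theta$ by $\theta-s\lambda/L_{j_0}$. This subtracts $\omega\lambda\cdot t$ from $h^\omega$. Heights below $-m$ remain negative, and all but $O(\Lambda^8)$ of the others become at most $1/2$. So (i) holds, a contradiction.
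\end{proof}

\section{Two local inequalities}

For rotations $\p=(\theta,a)$ and $\p^*=(\theta^*,a^*)$, put
\begin{gather*}
\dist(\p,\p^*)=\min\Big(1,\ \min_\pm\big(L\|\theta\mp\theta^*\|+1_{a\neq\pm a^*}\big)\Big),\\
\fl(w,\p^*)=\langle w,(\nu-1)1_{U(\p^*,0)}\rangle,\qquad\Err(\theta^*)=\min(\varepsilon,\D(\theta^*))+E.
\end{gather*}
The fluctuation $\fl$ is too large to discard in a single box. We keep it as a separate term, so that it can cancel between boxes. All our weights are bounded by $L^{2-r}$. Thus (R1) and the arithmetic-geometric mean inequality give
\begin{equation}\label{eq:fl}
|\langle w,(\nu-1)(1_V-1_{V'})\rangle|\leq L^{-1}w(V\triangle V')+E
\end{equation}
when $V$ is an intersection of two slabs and $V'$ is a slab. Also, $O(\Lambda^{10})$ points contribute $O(E)$ to $\langle w,f\rangle$.

\begin{proposition}\label{prop:frame}
Let $d=r+2$. There are a constant $c>0$ and a weight $w$ on $[4kL]^d$, with total mass $\asymp1$ and nonzero values $L^{-d+o(1)}$, as follows. For every admissible $f$ there are a rotation $\p$ and $s\in(0,s_0]\cup\{1\}$ such that all but $\Lambda^{10}$ points of $\supp f\cap[0,L/2]^d$ lie in $U(\p,s)$, and for every $\p^*$,
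\[
\ex(w)\leq\fl(w,\p^*)-cs+O\big(\varepsilon\dist(\p,\p^*)+\Err(\theta^*)\big).
\]
\end{proposition}

\begin{proof}
Take $\kappa,q_1,\eta$ from Lemma~\ref{lem:tri}, and put $\kappa_2=\eta/(200m)$. As $W$ is Riemann integrable, there is $q_2$ such that $\ex(w_j)>\kappa_2$ forces a $q_2$-part of mean at least $1/m+\kappa_2/3$. Choose $J_0$ and $R$ so that Lemma~\ref{lem:two} holds for both $(\kappa,q_1)$ and $(\kappa_2/3,q_2)$, and take $J\geq3(J_0+1)/\kappa_2$. At most $J_0+1$ cells have excess greater than $\kappa_2$, and every excess is at most $2$. Hence
\begin{equation}\label{eq:crude}
\frac1J\sum_j\ex(w_j)\leq2\kappa_2.
\end{equation}
Take $\tau$ with $Y_0=L/\log L$, and let $\tau'$ be its dilate by $R^J$. This is supported on small points. Define
\[
w=\frac1J\sum_jw_j+\eta\tau'.
\]
Since $\fl(w,\p^*)=o(1)$, we may take $s=1$ whenever $\ex(w)$ is below a negative constant. We then say that $f$ is \emph{deficient}.

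Let $j_0$ be the first cell for which (a) of Lemma~\ref{lem:tri} fails. If there is none, or if it satisfies (b), then all but $J_0+1$ cells have excess at most $-\kappa/m$. Then $\ex(w)\leq-\kappa/m+\kappa_2+\eta$, and $f$ is deficient.

So assume (c). Restrict $f$ to the range of cell $j_0$ and delete the exceptional points. Apply Lemma~\ref{lem:fine} repeatedly, starting from $s=s_0$ and deleting the exceptional points each time (i) holds. After $O(\log L)$ steps, either (ii) holds or \eqref{eq:srange} fails. In the second case take $I_0=I(a,s)$. We have deleted at most $\Lambda^{10}$ points. In both cases, the final $\p=(\theta,a)$ and $s$ satisfy \eqref{eq:fine} for the original $f$, up to an error $O(\disc(R^J\theta,L)+E)$. Moreover,
\begin{equation}\label{eq:tailf}
\langle\tau',f\rangle\leq\langle\tau',\nu1_{\theta\cdot x\in I_0}\rangle+O(E).
\end{equation}

If $\rho(R^J\theta)\geq1/20$, then Corollary~\ref{cor:tail}(i) gives $\ex(\tau')\leq-1/(60m)$. By \eqref{eq:crude}, $f$ is deficient.

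Otherwise we use Corollary~\ref{cor:tail}(ii) in \eqref{eq:tailf}. By bounded variation, $\langle w_j,1_{U(\p,0)}-1/m\rangle\ll\disc(R^J\theta,L)$, and the corollary absorbs all terms of this size. For $j<j_0$ we have $\ex(w_j)+\eta(|I_0|-1/m)\leq-\kappa/4$. Adding these bounds to \eqref{eq:fine} gives
\begin{align*}
\ex(w)\leq{}&\frac1J\sum_{j\geq j_0}\fl(w_j,\p)+\eta\langle\tau',(\nu-1)1_{\theta\cdot x\in I_0}\rangle\\
&-\frac s{C_0J}-\frac{\kappa j_0}{4J}+O\big(\min(\varepsilon,\Delta(R^J\theta))+E\big).
\end{align*}
If $j_0>0$, then $f$ is deficient. If $j_0=0$, we have the required containment.

Put $\delta=\dist(\p,\p^*)$. The sets in the first line differ from $U(\p^*,0)$ in weight $O(\min(1,s+\delta+\Delta(R^J\theta)))$. By \eqref{eq:fl}, we may replace that line by $\fl(w,\p^*)$ at a cost of $L^{-1}$ times this weight, plus $O(E)$. Finally, Corollary~\ref{cor:tail}(iii) gives $\min(\varepsilon,\Delta(R^J\theta))\ll\varepsilon\delta+\Err(\theta^*)$.
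\end{proof}

The second inequality charges for a disagreement between two rotations. Given $\p=(\theta,a)$, $\p'=(\theta',a')$ and $s,s'\in(0,s_0]\cup\{1\}$, define
\[
\cost=\begin{cases}1&\text{if }\max(s,s')=1\text{ or }\min(\|2\theta\|,\|2\theta'\|)\leq1/L,\\ \dist(\p,\p')&\text{otherwise.}\end{cases}
\]

\begin{proposition}\label{prop:link}
Let $d\in\{r-1,r\}$, and take $\tau$ with $Y_0=L/4$. Suppose that $0\leq f\leq\nu$, and that all but $2\Lambda^{10}$ points of $\supp f\cap\supp\tau$ lie in $U(\p,s)\cap U(\p',s')$. Then, for a constant $c>0$ and every $\p^*$,
\[
\ex(\tau)\leq\fl(\tau,\p^*)-\frac cB\cost+O\big(s+s'+\varepsilon\delta+\Err(\theta^*)\big),
\]
where $\delta=\dist(\p,\p^*)+\dist(\p',\p^*)$.
\end{proposition}

\begin{proof}
We may assume that $s,s'\leq s_0$ and that $\disc(\theta,L)\geq\disc(\theta',L)$. By Corollary~\ref{cor:tail}(i), we may also assume that $\rho(\theta)<1/20$. Let $\tau_0$ be the uniform distribution on $[L/4]^d$. We claim that
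\begin{equation}\label{eq:sep}
\tau_0\big(U(\p,0)\setminus U(\p',0)\big)+\disc(\theta,L)\gg\cost.
\end{equation}

Suppose first that the left side tends to $0$ along a sequence. Then the symmetric difference of the two sets has measure $o(1)$. Correlate their indicators with $e(-\theta\cdot x)$. Since $\theta\cdot x$ and $\theta'\cdot x$ are equidistributed, we get
\[
\widehat1_{I(a,0)}(1)=\sum_h\widehat1_{I(a',0)}(h)\gamma_h,\qquad\gamma_h=\lim\EE_{\tau_0}e((h\theta'-\theta)\cdot x).
\]
If $\gamma_h\neq0$, then $L\|h\theta'-\theta\|$ is bounded. By equidistribution this happens for at most one $h$, and not for $h=0$. Comparing absolute values forces $h=\pm1$ and $|\gamma_h|=1$. Hence $L\|h\theta'-\theta\|\to0$, and then $a=ha'$. Equidistribution also makes $L\|2\theta\|$ and $L\|2\theta'\|$ tend to infinity. So the cost tends to $0$.

It remains to prove \eqref{eq:sep} when the cost is below a small constant. After a change of sign, $a=a'$ and $L\|\theta-\theta'\|=\cost$. On a sub-box with sides $\gg L$, the small real number $(\theta'-\theta)\cdot x$ has constant sign and size $\asymp\cost$. Counting the points of this sub-box for which $\theta\cdot x$ is near the appropriate end of $I(a,0)$ proves the claim.

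Put $V=U(\p,s)\cap U(\p',s')$. Since $\tau\geq\tau_0/(2B)$, it follows from \eqref{eq:sep} and Corollary~\ref{cor:tail}(ii) that
\[
\tau(V)\leq\frac1m-\frac cB\cost+O\big(s+s'+\min(\varepsilon,\Delta(\theta))\big).
\]
We also have $\tau(V\triangle U(\p^*,0))\ll\min(1,s+s'+\delta+\Delta(\theta))$. We conclude by \eqref{eq:fl} and Corollary~\ref{cor:tail}(iii), as before.
\end{proof}

\section{Upper bound constructions}

\subsection{The construction}
We use Section 4 a second time, marking its parameters with a star. Take
\[
Q_*=L^{r+1},\qquad B_*=\lceil(\log L)^{r+10}\rceil,\qquad X=Q_*^{6T_*+10}.
\]
The initial length is $X$, and $u$ has the distribution of the variable $v$ in the definition of $\D$. We obtain a random pair $(v_*,Y_*)$, with $Y_*\geq Q_*^{10}$, and the probability $\rho_*(\theta)$ that it is null. Put
\[
b=\lceil2\log_2X\rceil,\qquad t=\lceil8\log_2b\rceil,\qquad M=t^t,\qquad n=\lfloor r\log_2L\rfloor.
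\]
Then $n\leq b\leq(\log L)^{O(1)}$, and $\varepsilon(bM)^{C}\to0$ for each fixed $C$.

Our set will have one \emph{block} for each vertex of the cube $\{0,1\}^n$. Each block has a \emph{hub carrier}, chosen uniformly from $[X]^r$. It also has $M$ \emph{leaf carriers}, indexed by $[t]^t$. Each of these is $v_*(y_1,\dots,y_r)$, for its own pair $(v_*,Y_*)$ and uniform $y_i\in[Y_*]$. All choices are independent. A leaf is \emph{null} for $\theta\in\TT$ if its pair is. Let $Z(\theta)$ be the number of blocks with a null leaf.

A \emph{frame} is a tuple $\bg=(\bc,x,y)$ of $r+2$ positive integers, where $\bc\in\NN^r$ is called its carrier. Deleting one entry of $\bc$ gives a \emph{core}. Relative to this core the frame has four \emph{ports}. These are the basis vectors of $\ZZ^{r+2}$ belonging to the deleted entry, to $x$ and to $y$, and the sum of the last two. A port carries the integer given by its inner product with $\bg$.

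A \emph{link} joins two frames, possibly equal, with a common core. It is either \emph{bare}, or it specifies a port in each frame, both carrying the same integer. The \emph{tuple} of the link is the core, followed by this integer if there is one.

A \emph{station} consists of a carrier $\bc$ and at most $r$ integers, its \emph{marks}. Its \emph{registers} are $2^0,\dots,2^b$, together with the positive numbers $2^j\lfloor x/2^j\rfloor$, where $x$ is a mark or an entry of $\bc$. Its frames are all $(\bc,x,y)$ with $x,y$ registers. Frames of different stations are regarded as different. We arrange the following stations in a graph.
\begin{itemize}
\item[(S1)] Each block has a \emph{hub}, with the hub carrier and no marks. Hubs adjacent in the cube are joined by a path of $r$ steps, which changes the carrier one entry at a time. All these are called \emph{cube stations}.
\item[(S2)] Fix a block and $i\in[r]$. The $i$th entries of the leaf carriers form an array on $[t]^t$. Extend it to $\{0,\dots,t\}^t$ so that $x_0=x_1+\dots+x_t$ along every axis-parallel line. For each entry $x$, take a station marked by $x$. For each line and $2\leq j\leq t$, take a station marked by $x_1+\dots+x_{j-1}$ and $x_j$. These stations have the hub carrier and are adjacent to the hub.
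\item[(S3)] For each leaf, take a path of $r$ steps from the hub, which changes the hub carrier into the leaf carrier one entry at a time. The new stations are marked by the entries of the leaf carrier.
\end{itemize}
Each block has $O(tM)$ stations of types (S2) and (S3), and all marks are at most $2^b$.

The \emph{light links} are all possible links within a station or between adjacent stations. There are $O(b^4)$ for each station or adjacent pair. A light link has \emph{mass} $tMb^{-5}$ if both its frames are in cube stations, and mass $b^{-5}$ otherwise. They will force the frames to follow one frequency, but too weakly to collect the loss at a null leaf. For that purpose each block also has $O(tM)$ \emph{heavy links}, of mass $1$. Let $\bc$ be its hub carrier, and fix a core $\bc^\circ$ of $\bc$.
\begin{itemize}
\item[(H1)] In (S2), consider the \emph{entry frames} $(\bc,x,x)$ and the \emph{gate frames} $(\bc,x_1+\dots+x_{j-1},x_j)$. Join each of them to the hub frame $(\bc,1,1)$ by a bare link. For each line, link the ports as in the circuit that computes $x_0$ from $x_1,\dots,x_t$ by successive additions. All these links have core $\bc^\circ$, and an entry frame always uses its first $x$.
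\item[(H2)] Let $x$ be an entry of a leaf carrier $\bc'$. Starting from the entry frame of $x$, link the frames $(\,\cdot\,,x,x)$ along the path (S3) consecutively at their first $x$. Link the last one to the corresponding carrier entry of the \emph{leaf frame} $(\bc',1,1)$. Join the leaf frame to itself by a bare link.
\end{itemize}
Write $\mu_\lambda$ for the mass of a link $\lambda$. The mass of a frame is $C_1$ times the total mass of its links, for a large constant $C_1$. The total mass per block is $O(tM)$. The links meeting a cube station have total mass $O(tM)$, and those meeting any other station have total mass $O(t)$.

Each frame or link defines a homomorphism $\pi:\ZZ^d\to\ZZ$, by inner product with its tuple. Push forward under $\pi$ the weight $w$ of Proposition~\ref{prop:frame} for a frame, or the weight $\tau$ of Proposition~\ref{prop:link} for a link. Multiply by the mass and sum over all frames and links. Let $p$ be $L^{r-2}$ times the result. It is supported on positive integers, and
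\[
\sum_yp(y)=L^{2r-2+o(1)},\qquad|\supp p|\leq L^{2r+3}.
\]
Let $\Theta\subset\TT$ be the set of multiples of $4^{-b}$.

\begin{lemma}\label{lem:carriers}
The carriers can be chosen so that each $\pi$ has at most $L^3$ zeros in $\X-\X$, the nonzero values of $p$ lie in $[L^{-5},1]$, and
\begin{equation}\label{eq:gain}
\sum_\lambda\mu_\lambda\min\big(\varepsilon,\D(\theta\bc_\lambda)\big)\leq\frac{Z(\theta)}{\log L}+L^5\qquad(\theta\in\Theta),
\end{equation}
where $\bc_\lambda$ is the core of $\lambda$.
\end{lemma}

\begin{proof}
A fixed nontrivial linear relation among the entries of a carrier has probability at most $Q_*^{-10}$. So with probability $1-o(1)$ no carrier satisfies such a relation with coefficients $O(L)$. Each $\pi$ then has $O(L^2)$ zeros in $\X-\X$, and each pushed-forward weight is at most $L^{1-r+o(1)}$.

Next take two frames or links that depend on disjoint sets of blocks, and a vector of positive coefficients for each. The integer represented by the first is a strictly increasing function of one of the uniform variables in its core, because the registers are nondecreasing in that variable. So the two integers agree with probability at most $Q_*^{-10}$. There are at most $L^{4r+5}$ cases. Hence, with probability $1-o(1)$, every integer receives weight from only $L^{o(1)}$ frames and links. The bounds on $p$ follow.

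Fix $\theta$, and put $\rho=\rho_*(\theta)$. We claim that every core $\bc$ satisfies
\begin{equation}\label{eq:mean}
\EE\min(\varepsilon,\D(\theta\bc))\ll\frac\rho{\log^7L}+L^{3-r}.
\end{equation}
This is clear if $\rho\geq1/20$, so assume otherwise. The core involves at most one pair $(v_*,Y_*)$, and the event that this pair is null contributes at most $\varepsilon\rho$. Condition on a pair that is not null, and on the value $u$ of the variable in $\D$. The entries of $\bc$ are then independent. Each has the form $v'y$, with $y$ uniform in $[Y']$, where $(v',Y')$ is $(1,X)$ or $(v_*,Y_*)$.

Let $q=q(uv'\theta,Y')$, defined with parameter $Q_*$. For $h\leq L^r$, let $q'=q(huv'\theta,Y')$, defined with parameter $L$. If $q'$ is finite, then $q'h\leq Q_*$, and so $q\mid q'h$. Thus \eqref{eq:ETq} gives
\[
\EE_y\frac1{1+L_*\|huv'y\theta\|}\ll\log L\,\Big(\frac1{L_*}+\frac{\gcd(q,h)}q\Big),
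\]
where the last term is omitted if $q=\infty$. Multiply these bounds for the $r-1\geq2$ entries. Since $\sum_{h\leq L^r}\gcd(q,h)^2/(hq^2)\ll(\log L)^2/q$, the conditional expectation is
\[
\ll L^{3-r}+(\log L)^{r+2}\Big(\frac1{q(u\theta,X)}+\frac1{q(uv_*\theta,Y_*)}\Big).
\]
The two bounds of Lemma~\ref{lem:tail} now give \eqref{eq:mean}.

Sort the cores into $L^{o(1)}$ classes, according to their position in a block, or their position along a cube edge and the direction of that edge. Cores in the same class are independent. Chernoff's inequality shows that in each class the sum of $\min(\varepsilon,\D(\theta\bc))$ is at most twice its mean plus $L$. It also gives
\[
Z(\theta)\geq\tfrac14\,2^n\min(1,M\rho)-L.
\]
Each statement fails with probability $e^{-\Omega(L)}$, so with probability $1-o(1)$ they hold for all $\theta\in\Theta$. The left side of \eqref{eq:gain} is then
\[
\ll2^ntM\min\Big(\varepsilon,\frac\rho{\log^7L}\Big)+L^4\ll\frac{2^n\min(1,M\rho)}{\log^6L}+L^4,
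\]
which proves \eqref{eq:gain}.
\end{proof}

Fix such carriers. Form $A$ by including each integer $y$ independently with probability $p(y)$. Put $\nu=1_A/p$ on $\supp p$, and $\nu=1$ elsewhere.

\begin{lemma}\label{lem:sample}
With probability $1-o(1)$, the pair $(\pi,\nu\circ\pi)$ is a model for every frame and link. Moreover, $|\sum_{y\in V}(1_A(y)-p(y))|\leq L^{r+3}$ for $V=\ZZ$ and for all $V=U((\theta,a),0)$ with $\theta\in\Theta$.
\end{lemma}

\begin{proof}
We have $\nu\leq L^5$, and $\pi$ is at most $L^3$-to-one on $\X$. By Hoeffding's inequality, each instance of (R1) or of the last assertion fails with probability $e^{-\Omega(L^2)}$.

For (R2), expand the square. The pairs $t,t'$ with $\pi(t-t')=0$ contribute at most $L^{13}|T||V|$. Any other pair contributes a sum $\sum_yn_y(\nu(y)-1)(\nu(y+z)-1)$, where $z>0$ and $\sum n_y^2\leq L^3|V|$. This sum depends only on $V$ and $t-t'$. Its terms, in increasing order of $y$, are martingale differences. By Azuma's inequality it is at most $\Lambda|V|^{1/2}$, except with probability $e^{-\Omega(L^2)}$. A union bound finishes the proof.
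\end{proof}

\subsection{Recovering one frequency}
Suppose that every frame $\bg$ is assigned a rotation $\p_\bg$ in dimension $r+2$ and a number $s_\bg$. We refer to the coordinates of the frequency as the \emph{values} of the frame. The lattice of a link embeds in the lattices of both its frames. Restricting the two rotations to it defines $\cost(\lambda)$, as in Section 6. Put $\C=\sum_\lambda\mu_\lambda\cost(\lambda)$.

\begin{lemma}\label{lem:decode}
There are $\theta\in\Theta$ and a centre $a$ such that, with $\delta_\bg=\dist(\p_\bg,(\theta\bg,a))$,
\[
\sum_{\lambda\text{ joining }\bg,\bg'}\mu_\lambda(\delta_\bg+\delta_{\bg'})\ll b^8\C+t
\qquad\text{and}\qquad Z(\theta)\ll\C+1.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: one station.} Let $\xi$ be the sum of the costs of the light links within a station $\Sigma$. We find a one-dimensional rotation $\p_\Sigma=(\theta_\Sigma,a_\Sigma)$ such that
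\begin{equation}\label{eq:station}
\dist(\p_\bg,(\theta_\Sigma\bg,a_\Sigma))\ll b\xi\quad\text{for all frames $\bg$ of }\Sigma.
\end{equation}
We may assume that $\xi<1/10$. Any two frames are linked on their whole carrier. After changes of sign, all frames thus have the same centre, and their values on the carrier are within $\xi/L$ of those of a fixed frame. Each link now attains its distance with the plus sign. Otherwise twice the value of one of its frames on its core would have norm at most $3\xi/L$, and a bare link would have cost $1$.

Hence each register $x$ has a value $\vartheta(x)\in\TT$, and all ports carrying $x$ agree with it up to $O(\xi/L)$. When $x$, $y$ and $x+y$ are registers, the frame $(\bc,x,y)$ shows that $\|\vartheta(x)+\vartheta(y)-\vartheta(x+y)\|\ll\xi/L$.

Start from $\vartheta(2^b)$ and halve it $b$ times, always taking the half nearest to the next $\vartheta(2^j)$. The previous error is halved at each step. We obtain $\theta_\Sigma$ with $\|2^j\theta_\Sigma-\vartheta(2^j)\|\ll\xi/L$ for all $j\leq b$. Every register is reached by adding at most $b+1$ powers of $2$, with all partial sums being registers. This proves \eqref{eq:station}.

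\emph{Step 2: all stations.} For one-dimensional rotations, let $\dist'$ be the distance obtained by applying $\dist$ to $((2^j\theta)_{j\leq b},a)$. The argument of Step 1 also fixes the relative sign of two adjacent stations, through their common core. It shows that $\dist'(\p_\Sigma,\p_{\Sigma'})$ is bounded by a constant times the sum of the costs of the light links within and between them.

Give weight $m_\Sigma=tM$ to cube stations, and $m_\Sigma=1$ to the others. By changing one coordinate at a time, we see that the mean distance between two random hubs is at most the sum, over the $n$ directions, of the mean distance across a cube edge in that direction. Let $\p=(\theta,a)$ be the rotation of a hub whose mean distance to the others is smallest. Every station is within $r$ steps of a hub, so
\[
\sum_\Sigma m_\Sigma\dist'(\p_\Sigma,\p)\ll nb^5\C.
\]
Passing from powers of $2$ to arbitrary registers costs a factor $O(b)$. We round $\theta$ to $\Theta$, which changes each $\delta_\bg$ by at most $L2^{-b}$. Together with \eqref{eq:station}, this gives
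\begin{equation}\label{eq:weak}
\sum_\Sigma m_\Sigma\max_{\bg\in\Sigma}\delta_\bg\ll b^7\C+1.
\end{equation}
The links meeting $\Sigma$ have total mass $O(tm_\Sigma)$, so the first assertion follows.

\emph{Step 3: null leaves.} Take a block with a null leaf. Let $\xi$ be the sum of the costs of its heavy links, plus $2^{-t}$ times the sum of $\delta_\bg$ over its entry frames. We show that $\xi\gg1$. Since $2^t\geq b^8$, summing over blocks and using \eqref{eq:weak} will prove the second assertion.

Suppose that $\xi$ is small. Use the bare links in (H1) to choose the signs of the entry and gate frames. As in Step 1, all links in (H1) then attain their distance with the plus sign. There are at least $2^t$ entry frames, so one of them has $\delta_\bg\leq\xi$. After changing all signs if necessary, the values of all these frames on $\bc^\circ$ are within $O(\xi/L)$ of $\theta\bc^\circ$. In particular, $\|2\theta\bc^\circ\|>1/(2L)$.

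For an array entry $x$ with frame $\bg$, let $\vartheta(x)$ be the value at the first $x$, and put
\[
\dev(x)=\min(1,L\|\vartheta(x)-x\theta\|).
\]
If $\delta_\bg\leq1/10$, then $\delta_\bg$ is attained with the plus sign. Thus $\dev(x)\leq10\delta_\bg$ in every case.

Along a line $l$ of an array, the relation $\vartheta(x_0)=\sum_j\vartheta(x_j)$ holds up to an error $\xi_l/L$, where $\sum_l\xi_l\leq\xi$. The numbers $x\theta$ satisfy it exactly. Hence, for each $x\in l$,
\[
2\dev(x)\leq\sum_{x'\in l}\dev(x')+\xi_l.
\]
Applying this in each of the $t$ directions in turn, we get
\[
\dev(x)\leq2^{-t}\sum_{x'}\dev(x')+\sum_l\xi_l\ll\xi,
\]
where $x'$ runs over the array.

The entries $x$ of the null leaf carrier have $\|x\theta\|\leq Q_*^{-2}$. So $L\|\vartheta(x)\|\ll\xi+o(1)$ for each of them. This bound is unaffected by signs, and it passes along the links (H2) to all the carrier values of the leaf frame. The bare link at that frame therefore has cost $1$, a contradiction.
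\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Fix $A$ as in Lemma~\ref{lem:sample}. Let $S\subseteq A$ have no solution in distinct integers, and put $f=1_S\nu$. Each pullback $f\circ\pi$, restricted to $\X$, is admissible. The quantity
\[
|S|-\frac1m\sum_yp(y)=\sum_yp(y)\Big(f(y)-\frac1m\Big)
\]
is $L^{r-2}$ times the sum of the excesses of all frames and links, weighted by their masses.

Proposition~\ref{prop:frame} assigns $\p_\bg$ and $s_\bg$ to every frame. Take $(\theta,a)$ from Lemma~\ref{lem:decode}. The box $[L/4]^d$ of a link embeds in $[0,L/2]^{r+2}$ for both its frames, so Proposition~\ref{prop:link} applies. In both propositions, let $\p^*$ consist of $\theta$ times the tuple, and the centre $a$. We now add up all the inequalities.

The terms $O(s+s')$ from the links are absorbed by the terms $-cs$ from the frames, provided $C_1$ is large. The fluctuations, multiplied by $L^{r-2}$, add up to
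\[
\sum_{y:\ \theta y\in I(a,0)}(1_A(y)-p(y))\leq L^{r+3}.
\]
The value of $\D$ for a link, or for either of its frames, is at most $\D(\theta\bc_\lambda)$. The total mass is at most $L^{r+1}$. By \eqref{eq:gain} and Lemma~\ref{lem:decode}, the remaining terms add up to at most
\[
-\frac cB\,\C+O\Big(\varepsilon b^8\C+\frac\C{\log L}+L^5+L^{r+1}E\Big).
\]
Since $B\ll(\log L)^{1/5}$, the coefficient of $\C$ is negative. As $E=L^{156-r}$, we conclude that
\[
|S|\leq\frac{|A|}m+L^{r+160},\qquad\text{where }|A|=L^{2r-2+o(1)}.
\]

It remains to obtain every cardinality. Let $N/m+g(N)$ be the minimum, over sets of $N$ positive integers, of the size of the largest subset with no solution in distinct integers. Taking unions of disjoint dilates shows that $g$ is subadditive. For large $N$, put $L=\lfloor N^{1/(2r-1)}\rfloor$, and use $\lfloor N/|A|\rfloor\leq L^2$ dilates of $A$. This gives $g(N)\leq L^{r+162}+g(N')$ for some $N'\leq N/2$. By induction,
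\[
g(N)\ll_rN^{(r+162)/(2r-1)}.
\]
Since $r$ can be arbitrarily large, Theorem~\ref{thm:upper} follows, and with it Theorem~\ref{thm:main}(ii).\qed

\section{Concluding remarks}

When $k=\ell+1$, the arc in Section 3 is symmetric and $\zeta$ is real, so our lower bound argument gives nothing. For the other irregular pairs, the principal character can contribute in Lemma~\ref{lem:symbol}. For $(4,2)$ its contribution accounts for the whole imaginary part of $\zeta$. We nevertheless expect the upper bound to be sharp in all cases.

\begin{conjecture}
For all $k>\ell\geq1$ we have $\M_{(k,\ell)}(N)=\frac N{k+\ell}+N^{1/2+o(1)}$. In particular, $\M_{(2,1)}(N)=N/3+N^{1/2+o(1)}$.
\end{conjecture}

Our compactness arguments give no explicit rate for the $o(1)$ in Theorem~\ref{thm:upper}. Also, the integers in our construction are of superpolynomial size, whereas those of Zhang \cite{Zh} are at most $N^2$.

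\begin{question}
For fixed $C$, how small can the excess over $N/(k+\ell)$ be among $N$-element subsets of $[N^C]$?
\end{question}

\begin{thebibliography}{99}
\bibitem{AK} N. Alon and D. J. Kleitman, \emph{Sum-free subsets}, in: A tribute to Paul Erd\H os, Cambridge Univ. Press, 1990, 13--26.
\bibitem{Bed} B. Bedert, \emph{Large sum-free subsets of sets of integers via $L^1$-estimates for trigonometric series}, arXiv:2502.08624.
\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. 47 (1993), 549--595.
\bibitem{Bou} J. Bourgain, \emph{Estimates related to sumfree subsets of sets of integers}, Israel J. Math. 97 (1997), 71--92.
\bibitem{Eb} S. Eberhard, \emph{F\o lner sequences and sum-free sets}, Bull. Lond. Math. Soc. 47 (2015), 21--28.
\bibitem{EGM} S. Eberhard, B. Green, and F. Manners, \emph{Sets of integers with no large sum-free subset}, Ann. of Math. 180 (2014), 621--652.
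\bibitem{El} P. Elias, \emph{Error-free coding}, Trans. IRE Prof. Group Inform. Theory 4 (1954), 29--37.
\bibitem{Er} P. Erd\H os, \emph{Extremal problems in number theory}, Proc. Sympos. Pure Math. 8, Amer. Math. Soc., 1965, 181--189.
\bibitem{HZ} D. Han and Q. Zhong, \emph{The lower bound for sum-free subsets of sets of integers}, arXiv:2611.38923.
\bibitem{JW} Y. Jing and S. Wu, \emph{The largest $(k,\ell)$-sum-free subsets}, arXiv:2001.05632.
\bibitem{JW2} Y. Jing and S. Wu, \emph{A note on the largest sum-free sets of integers}, arXiv:2011.09963.
\bibitem{LR} M. Lewko and M. Radziwi\l\l, \emph{Refinements of G\'al's theorem and applications}, arXiv:1408.2334.
\bibitem{Sz} B. Szegedy, \emph{Limits of functions on groups}, arXiv:1502.07861.
\bibitem{Tao} T. Tao, \emph{An inverse theorem for an inequality of Kneser}, arXiv:1711.04337.
\bibitem{Zh} X. Zhang, \emph{A logarithmic saving in the sum-free subset problem}, arXiv:2611.31828.
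\end{thebibliography}

\end{document}
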